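\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\II}{\mathit{II}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The Plateau problem at infinity for $n$-noids:\\
Spinor equations and the number of Alexandrov embedded solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A catenoidal end of a minimal surface in $\R^3$ carries a vector, its flux,
which records the direction of the axis and the logarithmic growth. The fluxes
of all ends add up to zero. The Plateau problem at infinity asks for the
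$n$-noids, that is, the surfaces of genus zero with $n$ catenoidal ends, which
have given fluxes $F_1,\dots,F_n$. For surfaces of constant mean curvature one
in hyperbolic space (CMC-1 surfaces), the corresponding data are the ideal
points of the ends and their rates of growth.

For three ends both problems are understood. The CMC-1 trinoids were classified
by Umehara and Yamada \cite{UY} and integrated explicitly by Bobenko,
Pavlyukevich and Springborn \cite{BPS}. For more ends, Rosenberg and Toubiana
\cite{RT} found minimal solutions with branch points. Kato, Umehara and Yamada
\cite{KUY1,KUY2} proved that an immersed solution exists for almost all data,
but not for all. Cos\'{\i}n and Ros \cite{CR} described the Alexandrov embedded
solutions when the fluxes are coplanar. Their method depends on a plane of
symmetry, which general $n$-noids lack. In $\Hy^3$, Pacard and Pimentel
\cite{PP} prescribed the ideal points, but not the growths.

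In this paper we solve the Euclidean problem for Alexandrov embedded surfaces
with any number of ends and arbitrary flux (Theorem~\ref{t.main}).
\emph{For $n\ge3$, nonzero vectors $F_1,\dots,F_n$ with sum zero are the fluxes
of an Alexandrov embedded $n$-noid if and only if they do not lie on one line.
There are at most $(n-2)!$ such surfaces, and for almost all data there are
exactly $(n-2)!$.} For every flux, the number of solutions with multiplicity
equals a number of planar polygons.

The proof uses the global spinors of \cite{BPS}. With the flux fixed, the period
problem is holomorphic, so every isolated solution counts positively. The main
work is to show that no Alexandrov embedded solution is lost when the flux
vectors are flattened linearly into a plane.

The same spinors then give the hyperbolic result (Theorem~\ref{t.hyp}). For any
distinct ideal points $p_i$ and any positive numbers $w_i<\sum_{j\ne i}w_j$,
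there are Alexandrov embedded CMC-1 $n$-noids with ends at the $p_i$ and growths
$tw_i$ for all small $t>0$. For almost all data there are at least $(n-2)!$ of
them. The weak inequalities are necessary. We do not determine how large $t$ can
be.

\section{The spinor representation of $n$-noids}

We identify $\R^3$ with the traceless hermitian $2\times2$ matrices, where
$|X|^2=-\det X$. For column vectors $u,v\in\C^2$ put
\begin{gather*}
[u,v]=u_1v_2-u_2v_1,\qquad u^\perp=(-u_2,u_1),\qquad
\hat u=(-\bar u_2,\bar u_1)^T,\\
u\odot v=uv^\perp+vu^\perp,\qquad
N(u)=\frac{uu^*-\hat u\hat u^*}{|u|^2}=-\frac{u\odot\hat u}{|u|^2}.
\end{gather*}
The product $\odot$ identifies the symmetric square of $\C^2$ with the traceless
matrices, and $N(u)$ is a unit vector in $\R^3$. A pair of holomorphic spinors
$s=(P,-Q)^T$ without common zeros defines the one-form
\begin{equation}\label{A}
A=s\,s^\perp dz=\begin{pmatrix}PQ&P^2\\-Q^2&-PQ\end{pmatrix}dz .
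\end{equation}
The equation $dx=A+A^*$ describes a conformal minimal immersion with metric
$|s|^4|dz|^2$ and normal $N=N(s)$.

Until Section~\ref{s.hyp}, an \emph{$n$-noid} is a minimal immersion $x$ of
$M=\hat\C\setminus\{z_1,\dots,z_n\}$ into $\R^3$ with catenoidal ends. The ends
are labelled, and we identify surfaces which differ by a translation or a change
of parameter. The spinors of an $n$-noid are rational with simple poles at the
$z_i$, and its Gauss map has degree $n-1$ \cite[Lemmas 2.1, 2.2]{KUY1}.

The \emph{flux} of a closed curve is the integral of its unit conormal, divided
by $2\pi$. For a curve around $z_i$, with the conormal pointing into the end, it
is
\begin{equation}\label{flux}
F_i=-2\Res_{z_i}A=a_iN_i .
\end{equation}
Here $N_i=N(z_i)$, and the end is a graph of height $a_i\log|\zeta|+O(1)$ over
the $\zeta$-plane orthogonal to $N_i$. We call $a_i$ the \emph{growth}. The
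immersion is single-valued if and only if all residues of $A$ are hermitian.

A \emph{configuration} is an $n$-tuple $F$ of nonzero vectors with sum zero,
$n\ge3$. We write $F_I=\sum_{i\in I}F_i$. Choose $y_i\in\C^2$ with
$F_i=-2\,y_i\odot\hat y_i$. An $n$-noid with flux $F$ and positive growths has
$N_i=N(y_i)$, so its spinors have the form
\begin{equation}\label{s}
s=\sum_{j=1}^n\frac{y_j}{\alpha_jz+\beta_j},\qquad
\xi_j=(\alpha_j,\beta_j)^T,\qquad [\xi_i,\xi_j]\ne0\quad(i\ne j).
\end{equation}
M\"obius transformations of $z$ and the change $s\to-s$ correspond to the action
of $SL(2,\C)$ on $\xi=(\xi_1,\dots,\xi_n)$. Normalizing $\xi_1=(1,0)^T$ and
$\alpha_2=0$ identifies the quotient $\mathcal X$ with an open subset of
$\C^{2n-3}$. A direct computation gives
\begin{equation}\label{eta}
\Res_{z_i}A=y_i\odot\eta_i,\qquad
\eta_i=\sum_{j\ne i}\frac{y_j}{[\xi_i,\xi_j]} .
\end{equation}
Comparing with \eqref{flux}, we obtain a homogeneous form of the equations of
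\cite[Theorem 2.4]{KUY1}.

\begin{Proposition}
The $n$-noids with flux $F$ and positive growths correspond bijectively to the
solutions $\xi\in\mathcal X$ of
\begin{equation}\label{main}
\sum_{j\ne i}\frac{y_j}{[\xi_i,\xi_j]}=\hat y_i,\qquad i=1,\dots,n,
\end{equation}
for which the spinor \eqref{s} has no zeros.
\end{Proposition}

Suppose the $F_i$ are not collinear. Then two of the $y_i$ are independent, so
\[
Y=\Big\{(\delta_1,\dots,\delta_n)\in(\C^2)^n:\ \sum y_i\odot\delta_i=0\Big\}
\]
has dimension $2n-3$. Both $\sum y_i\odot\eta_i$ and $\sum y_i\odot\hat y_i$
vanish. Hence the solutions of \eqref{main} are the zeros of the holomorphic map
\begin{equation}\label{Phi}
\Phi:\mathcal X\to Y,\qquad \Phi(\xi)=(\eta_i-\hat y_i)_{i=1}^n,
\end{equation}
between spaces of equal dimension. The \emph{multiplicity} of an isolated zero
is its local degree. It is positive, and equals one exactly when $d\Phi$ is
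invertible. It does not depend on the phases of the $y_i$, which can be absorbed
in the $\xi_i$.

\section{Catenoidal ends and Alexandrov embeddedness}\label{s.ends}

\begin{Definition}
An immersion of $M=\hat\C\setminus\{z_1,\dots,z_n\}$ into $\R^3$ or $\Hy^3$ is
\emph{Alexandrov embedded} if $\hat\C$ is the boundary of a compact connected
3-manifold $\overline W$ and the immersion extends to a proper immersion of
$W=\overline W\setminus\{z_1,\dots,z_n\}$.
\end{Definition}

We denote the extension by $x$ as well. It makes $W$ a complete flat manifold
with boundary. We orient $M$ so that $N$ points into $W$.

\begin{Lemma}\label{l.end}
All ends of an Alexandrov embedded $n$-noid have positive growth. Outside a
large ball, $W$ has $n$ components. The $i$-th is mapped homeomorphically onto
the region above the $i$-th end, where $N_i$ is the upward direction.
\end{Lemma}

We need the sign of the growth to persist in all rescaled limits. For $p\in M$,
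let $\ell(p)\le\infty$ be the length of the segment in $W$ which leaves $p$ in
the direction $N$ and runs until it meets $M$ again. Let $\II$ be the second
fundamental form, and define the curvature scale
\[
r(X)=\inf_{p\in M}\max\big(|x(p)-X|,\ |\II(p)|^{-1}\big),\qquad X\in\R^3 .
\]
This function is positive and 1-Lipschitz.

\begin{Lemma}\label{l.thick}
There is $c_n>0$ such that $\ell(p)\ge c_n\,r(x(p))$ at every point of every
Alexandrov embedded $n$-noid.
\end{Lemma}

\begin{Lemma}\label{l.limit}
Let $M_m$ be a sequence of Alexandrov embedded $n$-noids, with arbitrary
positions and sizes. Suppose that domains in $M_m$ converge smoothly on compact
sets to a non-flat complete annular end $E$ of finite total curvature. Then $E$
is a catenoidal end of positive growth.
\end{Lemma}

These three lemmas are proved in Appendix~\ref{proofs}.

Now consider an $n$-noid with positive growths. For large $T$, the level curve
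$\langle x,N_i\rangle=T$ on the $i$-th end is a planar Jordan curve. Beyond it,
the end is a graph over the exterior of this curve, and the height increases
radially. Replacing each end by the flat disc inside the curve gives a piecewise
smooth immersed sphere. A compact immersed 3-manifold which this sphere bounds
on the side of $N$ will be called a \emph{core}.

If there is a core, attach to each disc the region above the disc and the graph.
This shows that the surface is Alexandrov embedded. Conversely, on an Alexandrov
embedded surface the discs at very high levels lift to $W$ by
Lemma~\ref{l.end}. Lower them to the level $T$. By the maximum principle their
interiors touch neither $M$ nor each other. Removing the regions which they
sweep out leaves a core.

\begin{Proposition}\label{p.open}
Let $(\xi^m,y^m)\to(\xi,y)$ be solutions of \eqref{main}, and suppose the limit
defines an $n$-noid $M$. If $M$ is Alexandrov embedded, so are the surfaces
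$M_m$ for large $m$. If all $M_m$ are Alexandrov embedded, so is $M$.
\end{Proposition}

\begin{proof}
For large $m$ the spinors have no zeros. Their expansions at the poles converge,
so one level $T$ serves for all the surfaces, and the truncated spheres converge
piecewise smoothly.

A small perturbation of the boundary of a core again bounds a core. Indeed, one
extends the core by an outer collar and moves the boundary inside the two-sided
collar. This proves the first statement.

The size of the admissible perturbations depends only on the geometry of the
boundary and on the width of an embedded inner collar. For the cores of the
$M_m$ this width is bounded below. Near the discs this holds because the cut
could have been made at a slightly lower level. Elsewhere it follows from
Lemma~\ref{l.thick}: the curvatures are uniformly bounded, and a collar thinner
than the focal distance first touches itself along a segment normal to $M_m$ at
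both ends. So the limit sphere is an admissible perturbation for large $m$.
\end{proof}

\section{$n$-noids. Compactness}

A sequence of $n$-noids can degenerate when a partial sum of the fluxes tends to
zero or becomes parallel to the flux of an end. We show that no degeneration
occurs if these coincidences hold exactly along the sequence. Call a convergent
sequence of configurations $F^m\to F$ \emph{admissible} if, for all $I$, $i$ and
$m$,
\begin{equation}\label{adm}
F_I=0\ \Rightarrow\ F_I^m=0,\qquad
F_I\times F_i=0\ \Rightarrow\ F^m_I\times F^m_i=0 .
\end{equation}
We choose the spinors so that $y^m\to y$.

\begin{Proposition}\label{p.compact}
Let $F^m\to F$ be admissible, and let $\xi^m\in\mathcal X$ define Alexandrov
embedded $n$-noids $M_m$ with flux $F^m$. Then a subsequence of $\xi^m$
converges in $\mathcal X$, and the limit defines an Alexandrov embedded $n$-noid
with flux $F$.
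\end{Proposition}

\begin{proof}
We pass to subsequences without comment.

\emph{Step 1. There is only one scale.} Suppose that translates of
$\lambda_mM_m$ contain domains converging to a non-flat end of finite total
curvature. By Lemma~\ref{l.limit} its flux is nonzero. This flux is the limit of
$\lambda_mF^m_I$ for some $I$. By \eqref{adm} we have $F_I\ne0$, so $\lambda_m$
has a finite positive limit.

In particular the curvatures of the $M_m$ are uniformly bounded. Otherwise,
rescaling by $\lambda_m=\max|\II|\to\infty$ about a point of maximal curvature
would give a complete non-flat limit of finite total curvature.

\emph{Step 2. The limit consists of $n_k$-noids.} Apply fact (d) of
Appendix~\ref{facts} to the Gauss maps. It gives $L$ sequences of M\"obius
coordinates, in which the Gauss maps converge to nonconstant maps
$G^1,\dots,G^L$ with $\sum\deg G^k=n-1$.

In the $k$-th coordinate, write $s_m$ as a polynomial vector divided by a
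polynomial, and normalize the coefficients of both. This gives $\lambda_m>0$
such that $\sqrt{\lambda_m}\,s_m$ converges, off a finite set, to a nonzero
rational spinor $s^k$ with Gauss map $G^k$. A nonzero spinor on the sphere has a
pole, and each pole is a non-flat end of the limit surface. By
Lemma~\ref{l.limit} these ends are catenoidal with positive growth. By Step 1 we
may take $\lambda_m=1$.

Let $q$ be a point which is not a pole of $s^k$. A small circle about $q$ gives
a short simple closed curve in $M_m$. Since the curvature is bounded, this curve
bounds a disc in $M_m$ of small area, on which the normal is almost constant.
The side not containing $q$ has area bounded below, so this disc is the side
containing $q$. Thus no puncture and no other bubble of the Gauss map approaches
$q$, and $s_m\to s^k$ uniformly near $q$. One component of $s_m$ has no zeros
near $q$, so $s^k(q)\ne0$ by Hurwitz's theorem.

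Hence $s^k$ defines an $n_k$-noid $\Sigma^k$, and $\sum(n_k-1)=n-1$. If $L=1$,
the limit has $n$ distinct simple poles. Then $\xi^m$ converges, and
Proposition~\ref{p.open} finishes the proof. It remains to exclude $L\ge2$.

\emph{Step 3. The region between the pieces.} Remove from each $\Sigma^k$ the
coordinate discs of radius $\varepsilon$ about its poles. For large $m$ the
remaining compact sets correspond to disjoint domains in $M_m$. Their complement
has total curvature $o(1)$, where first $m\to\infty$ and then
$\varepsilon\to0$. If $L\ge2$, some component $U$ of the complement has $b\ge2$
boundary curves. They lie on ends of different pieces, say $\gamma_k$ on an end
$E_k$ of $\Sigma^k$, $k=1,\dots,b$.

Let $e$ be the number of punctures in $U$. As a boundary curve of $U$, each
$\gamma_k$ has total geodesic curvature $-2\pi+o(1)$. The Gauss--Bonnet formula
reads
\[
\int_UK+2\pi e-2\pi b+o(1)=2\pi(2-e-b).
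\]
So $e=1$. Let $z_i$ be this puncture.

The Gauss map sends each $\gamma_k$ into a small disc. If it took a value
outside these discs on $U$, it would cover their whole complement, which its
small area forbids. As $U$ is connected, the Gauss map is almost constant on
$U$. Therefore all the ends $E_k$ have the limit normal $N_i=F_i/|F_i|$, and
their fluxes are $a_kN_i$ with $a_k>0$.

The flux of $\gamma_k$ in $M_m$ is a partial sum of the $F^m_j$. By \eqref{adm}
it is \emph{exactly} parallel to $F_i^m$.

\emph{Step 4. A residue identity.} Apply a convergent sequence of rotations so
that $F_i^m$ is a positive multiple of $\operatorname{diag}(1,-1)$. Then the
periods of $A$ on $U$ are diagonal. So $P^2dz$ and $Q^2dz$ are exact on $U$.
Write $P^2dz=d\varphi$.

At a catenoidal end $z=0$ with this normal and growth $a$, we have
$P=P_0/z+O(1)$, $Q=Q_0+O(z)$ and $P_0Q_0=-a/2$. Hence
\[
\Res PQ\,dz=-\frac a2,\qquad \Res\varphi\,Q^2dz=-\frac{a^2}4 .
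\]
Apply the residue theorem on $U$ to these two forms. The integral of
$\varphi\,Q^2dz$ over $\gamma_k$ is unchanged if a constant is added to
$\varphi$, because $Q^2dz$ is exact. It therefore converges to $2\pi i$ times
the residue at $E_k$. In the limit we get
\[
|F_i|=a_1+\dots+a_b,\qquad |F_i|^2=a_1^2+\dots+a_b^2 .
\]
This is impossible for $b\ge2$ positive numbers.
\end{proof}

\begin{Remark}
The splitting into pieces follows the pattern of the compactness theorems of Ros
\cite{Ros} and Cos\'{\i}n and Ros \cite{CR}. Step 4 is a local version of a
known obstruction for surfaces with parallel ends, due to P\'erez; see the
introduction of \cite{KUY1}.
\end{Remark}

\begin{Corollary}\label{c.nu}
A non-collinear configuration $F$ is the flux of finitely many Alexandrov
embedded $n$-noids. Let $\nu(F)$ be the sum of their multiplicities. Then
$\nu(F')\ge\nu(F)$ for all $F'$ near $F$. If $F^m\to F$ is admissible, then
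$\nu(F^m)=\nu(F)$ for large $m$.
\end{Corollary}

\begin{proof}
By Proposition~\ref{p.open} the Alexandrov embedded solutions form an open
subset of $\Phi^{-1}(0)$. A constant sequence is admissible, so this subset is
compact. A compact analytic subset of an open set in $\C^{2n-3}$ is finite.

Surround its points by small disjoint balls which contain no other zeros. For
$F'$ near $F$ the perturbed map has $\nu(F)$ zeros in these balls, counted with
multiplicity. They are Alexandrov embedded by Proposition~\ref{p.open}. Along an
admissible sequence there are eventually no others, by
Proposition~\ref{p.compact}.
\end{proof}

Compactness was combined with a holomorphic flux map in a similar way by Meeks,
P\'erez and Ros \cite{MPR} in their study of Riemann's examples.

\section{$n$-noids. Coplanar flux}

A \emph{polygonal disc} is a compact flat disc whose boundary consists of
straight edges, together with a locally isometric map of its interior into $\C$,
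taken up to translation. The angles at the vertices are arbitrary positive
numbers. For a configuration $F$ in the horizontal plane $\C$, let $D(F)$ be the
number of polygonal discs whose positively oriented boundary consists of $n$
labelled edges with vectors $F_1,\dots,F_n$, in any cyclic order. We use the
following result of \cite{CR}, which is also stated in
\cite[Proposition 1, Theorem 1]{Ma}.

\begin{Theorem}[Cos\'{\i}n and Ros]\label{t.CR}
Let $F$ be a horizontal configuration.
\begin{description}
\item[(i)] Every Alexandrov embedded $n$-noid with flux $F$ is symmetric in a
horizontal plane. The reflection induces an antiholomorphic involution $\sigma$
of $\hat\C$, and the vertical component $N^3$ of the normal vanishes exactly on
the circle fixed by $\sigma$.
\item[(ii)] These $n$-noids correspond bijectively to the polygonal discs
counted by $D(F)$.
\end{description}
\end{Theorem}

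To compute $\nu(F)$ we need the multiplicities as well.

\begin{Lemma}\label{l.simple}
If $F$ is horizontal and not collinear, every Alexandrov embedded solution has
multiplicity one. Hence $\nu(F)=D(F)$.
\end{Lemma}

\begin{proof}
Choose $z$ so that all $z_i$ are finite. Let $\dot\xi$ lie in the kernel of
$d\Phi$. The variation $\dot A=s\odot\dot s\,dz$ has no residues, so it has a
rational primitive $V$. Near $z_i$,
\[
V=-\dot z_i\,ss^\perp+\mathrm{const}\cdot\frac{y_iy_i^\perp}{z-z_i}+O(1).
\]
Extend the scalar product complex bilinearly and put $u=\langle V,N\rangle$. The
real and imaginary parts of $u$ are normal components of variations through
minimal surfaces, so $\Delta u+|\nabla N|^2u=0$. We have
$\langle ss^\perp,N\rangle=0$ and
$\langle y_iy_i^\perp,N\rangle=O(|z-z_i|)$. So $u$ is bounded, and extends to a
smooth solution on $\hat\C$.

On a disc bounded by the fixed circle of $\sigma$, the solution $N^3$ has one
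sign and zero boundary values. It therefore spans the first Dirichlet
eigenspace, and $u-u\circ\sigma$ is a multiple of $N^3$. Adding a constant to
$V$, we achieve $u\circ\sigma=u$.

Put $\chi=[s,\dot s]/[s,s']$ and $V_1=V-\chi\,ss^\perp$. Since $\dot s-\chi s'$
is proportional to $s$, we have $dV_1=\kappa A$ with a rational function
$\kappa$. Also $u=\langle V_1,N\rangle$, so $du=\langle V_1,dN\rangle$. In the
spherical metric $g=\langle dN,dN\rangle$ this gives, off a finite set,
\[
\nabla du+u\,g=\kappa\,\langle A,dN\rangle .
\]
The right hand side is $-\kappa$ times the Hopf differential, so it has type
$(2,0)$. The left hand side is invariant under $\sigma$, which exchanges the
types $(2,0)$ and $(0,2)$. Hence $\kappa=0$, and $V=\chi\,ss^\perp$ up to a
constant.

The form $A$ has no zeros and has double poles at the $z_i$, where $V$ has at
most double poles. So the vector field $\chi\,\partial_z$ is holomorphic on
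$\hat\C$. Thus $\dot A$ comes from an infinitesimal M\"obius transformation, and
$\dot\xi=0$ in $T\mathcal X$.
\end{proof}

\begin{Definition}
A configuration is \emph{generic} if $F_I\times F_i\ne0$ for every $i$ and every
nonempty proper subset $I$ of $\{1,\dots,n\}\setminus\{i\}$.
\end{Definition}

In a generic configuration no nonempty proper partial sum vanishes. The next
lemma reduces to the count of one-forms with a single zero and given residues.
That count is known \cite{GT}, and we include the short argument.

\begin{Lemma}\label{l.count}
If $F$ is horizontal and generic, then $D(F)=(n-2)!$.
\end{Lemma}

\begin{proof}
Given a polygonal disc, identify all its vertices and glue a half-infinite flat
cylinder to each edge. The result is a sphere with a meromorphic one-form
$\omega$. It has $n$ simple poles, and a single zero of order $n-2$ at the
vertex. With a suitable sign of $\omega$, the periods around the poles are the
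$F_j$.

Conversely, let $\omega$ be such a form. In the flat metric $|\omega|$, the
$i$-th pole lies in a maximal half-infinite cylinder of circumference $|F_i|$.
Its boundary consists of straight simple loops through the zero, parallel to
$F_i$. The period of each loop is a nonzero partial sum, so by genericity it is
$\pm F_i$. Hence there is only one loop.

A straight line which enters a half-infinite cylinder transversally never leaves
it. Since no two $F_i$ are parallel, the $n$ closed cylinders meet only at the
zero. Their complement is an open disc, whose completion is a polygonal disc.
The two constructions are inverse to each other.

Put the zero at $\infty$ and the poles at $b_1,\dots,b_{n-1}$ and $b_n=0$. Then
$2\pi i\,\omega=\sum F_j\,dz/(z-b_j)$, and the condition at $\infty$ is
\[
\sum_jF_j\,b_j^{\,k}=0,\qquad k=1,\dots,n-2 .
\]
These are equations of degrees $1,\dots,n-2$ in the projective space with
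coordinates $b_1,\dots,b_{n-1}$. The same equation holds for $k=0$.

In every solution $b_1,\dots,b_n$ are distinct. Otherwise, grouping equal $b_j$
and using the Vandermonde determinant, we would find a vanishing proper partial
sum. The Jacobian $(kF_jb_j^{k-1})$ then has rank $n-2$. By B\'ezout's theorem
there are $(n-2)!$ solutions.
\end{proof}

\section{$n$-noids. The number of solutions}

Let $F$ be a non-collinear configuration. Choose the vertical direction so that
it is neither parallel to a nonzero $F_I$ nor orthogonal to a nonzero
$F_I\times F_i$. Almost every direction has this property. For $0\le\tau\le1$,
let $F^\tau$ be obtained by multiplying all vertical components by $\tau$. Then
$F^1=F$, and $F^0$ is the horizontal projection of $F$.

The horizontal part of $F^\tau_I$ and the vertical part of
$F^\tau_I\times F^\tau_i$ do not depend on $\tau$, and linear relations are
preserved. So the same partial sums and the same cross products vanish for all
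$\tau\in[0,1]$. Every convergent sequence in this family is therefore
admissible. Corollary~\ref{c.nu} and Lemma~\ref{l.simple} give
\begin{equation}\label{formula}
\nu(F)=\nu(F^0)=D(F^0).
\end{equation}

\begin{Theorem}\label{t.main}
Let $n\ge3$, and let $F_1,\dots,F_n\in\R^3$ be nonzero vectors with sum zero.
\begin{description}
\item[(i)] There is an Alexandrov embedded $n$-noid with these fluxes if and
only if they do not lie on one line.
\item[(ii)] In this case the number of such $n$-noids, counted with
multiplicity, is $D(F^0)$. It is at most $(n-2)!$, with equality if $F$ is
generic.
\item[(iii)] For $F$ outside a closed set of measure zero, there are exactly
$(n-2)!$ distinct Alexandrov embedded $n$-noids with flux $F$.
\end{description}
\end{Theorem}

\begin{proof}
Let $F$ be non-collinear. Then so is $F^0$. Ordered by their directions, the
$F_i^0$ are the edges of a convex polygon. So $\nu(F)\ge1$ by \eqref{formula}.

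Suppose an Alexandrov embedded $n$-noid has collinear fluxes. Then
Theorem~\ref{t.CR}(i) applies to every plane containing their line. The preimage
under the Gauss map of each great circle through $\pm N_1$ is thus a smooth
circle, and contains no branch point. These great circles cover the sphere. So
the Gauss map has degree one and $n=2$. This proves (i).

If $F$ is generic, so is $F^0$, and $\nu(F)=(n-2)!$ by Lemma~\ref{l.count}.
Generic configurations are dense, so Corollary~\ref{c.nu} gives
$\nu(F)\le(n-2)!$ in general. This proves (ii).

The generic configurations form an open set of full measure. On this set
consider, in local coordinates, the product of $\det d\Phi$ over the Alexandrov
embedded solutions, with multiplicity. Locally it is a symmetric function of the
zeros, in fixed balls, of a map which depends holomorphically on parameters that
are real analytic in $F$. So it is real analytic in $F$. By
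Lemma~\ref{l.simple} it is nonzero at coplanar configurations, and the path
$F^\tau$ joins every generic configuration to a coplanar one within the generic
set. Hence its zero set has measure zero. Off this set all multiplicities are
one, which proves (iii).
\end{proof}

\section{CMC-1 $n$-noids in $\Hy^3$}\label{s.hyp}

We view $\Hy^3$ as the positive hermitian matrices of determinant one. The
global form of Bryant's representation \cite{Br} given in
\cite[Theorem 3]{BPS} says the following. If $A$ is as in \eqref{A} and
$d\Psi=A\Psi$ has a solution in $SL(2,\C)$ with unitary monodromy, then
$f=\Psi\Psi^*$ is a CMC-1 immersion.

We apply this to $\sqrt t\,s$, with $s$ as in \eqref{s} and $t>0$. The ideal
point of the $i$-th end is $[y_i]\in\C P^1$. By \cite[Corollary 2]{BPS}, the
local monodromy has the eigenvalues $e^{\pm\pi iw}$, where
\[
w=1-\sqrt{1-4t\,[y_i,\eta_i]} .
\]
We call $w$ the \emph{growth} of the end. The embedded catenoid cousins have
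$0<w<1$. In the upper half-space model, such an end at $\infty$ is a graph whose
height is asymptotic to a multiple of $|\zeta|^w$.

If an $n$-noid has growths $w_i\in(0,1)$, its monodromy matrices lie at distance
$\pi w_i$ from the identity in $SU(2)=S^3$. Their product is the identity. So
the inequalities $w_i\le\sum_{j\ne i}w_j$ are necessary.

\begin{Theorem}\label{t.hyp}
Let $p_1,\dots,p_n$ be distinct ideal points of $\Hy^3$, and let
$w_1,\dots,w_n$ be positive numbers with $w_i<\sum_{j\ne i}w_j$ for all $i$.
Then for every sufficiently small $t>0$ there is an Alexandrov embedded CMC-1
$n$-noid whose $i$-th end has ideal point $p_i$ and growth $tw_i$. For almost
all $(p,w)$ there are at least $(n-2)!$ such surfaces for every sufficiently
small $t$.
\end{Theorem}

The deformation of minimal surfaces into CMC-1 surfaces is due to Umehara and
Yamada, and was used for symmetric examples in \cite{RUY}. Here a local degree
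takes the place of symmetry and nondegeneracy.

\begin{proof}
\emph{Step 1. The centre.} The inequalities force $n\ge3$. Let $b_i$ be a
Busemann function of $p_i$. The Hessian of $b_i$ is nonnegative and vanishes
only in the direction of $p_i$, so $\sum w_ib_i$ has positive definite Hessian.
Along each geodesic ray its slope tends to $\sum w_j$ or to $\sum w_j-2w_i$,
which are positive. So it has a nondegenerate minimum, the conformal barycentre
of \cite{DE}. We move this point to the identity matrix.

For $X\in\R^3$ near $0$, choose representatives $y_i=y_i(X)$ of the points
$e^{-X}p_i$, smooth in $X$, with $2|y_i|^2=w_i$. Put $F_i(X)=w_iN(y_i)$ and
$B(X)=\sum F_i(X)$. Up to the isometry $e^X$, the vector $-B(X)$ is the gradient
of $\sum w_ib_i$ at $e^{2X}$. Hence $B(0)=0$ and $dB(0)$ is invertible.

The $F_i(0)$ have distinct directions, so they are not collinear. Let $\xi^0$ be
one of the solutions given by Theorem~\ref{t.main}.

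\emph{Step 2. Unitary monodromy.} Solve $d\Psi=tA\Psi$ with $\Psi$ equal to the
identity at a base point. Let $\mathcal M_i$ be the monodromy matrices along
standard generators. By \eqref{eta},
\[
R_i=\frac{\log\mathcal M_i}{2\pi i\,t}
\]
extends continuously to $t=0$, with value $y_i\odot\eta_i$. Consider the $4n-3$
real equations
\begin{equation}\label{unitary}
R_i-R_i^*=0\quad(i<n),\qquad \re\det R_i+\frac{w_i^2}4=0\quad(i\le n)
\end{equation}
in the $4n-3$ real unknowns $(\xi,X)$. They imply that $\mathcal M_i$ is unitary
for $i<n$, hence also for $i=n$, and that the growths are $tw_i$.

Let $t=0$ and $\delta_i=\eta_i-\hat y_i$. Then
\[
R_i=-\tfrac12F_i(X)+y_i\odot\delta_i,\qquad
\sum y_i\odot\delta_i=\tfrac12B(X).
\]
So $\delta$ lies in the real vector space, of dimension $4n-3$, on which
$\sum y_i\odot\delta_i$ is hermitian. As functions on this space, the left hand
sides of \eqref{unitary} have an invertible differential at $\delta=0$. Indeed,
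on its kernel all $y_i\odot\delta_i$ are hermitian. Each has the eigenvector
$y_i$, so it is a real multiple of $F_i(X)$. The determinant equation makes this
multiple zero.

Up to sign, the local degree of \eqref{unitary} at $(\xi^0,0)$ is therefore that
of the map $(\xi,X)\mapsto\delta$. In a smooth splitting of the target, this map
is $(\delta'(\xi,X),\frac12B(X))$ with $\delta'(\xi,0)=\Phi(\xi)$. Since $B$
vanishes only at $X=0$, the zero is isolated, and replacing $\delta'(\xi,X)$ by
$\Phi(\xi)$ does not change the degree. So the degree is, up to sign, the
multiplicity of $\xi^0$. It is not zero.

Consequently \eqref{unitary} has solutions $(\xi^t,X^t)$ for all small $t$,
which tend to $(\xi^0,0)$. The spinors have no zeros, and we obtain CMC-1
immersions $f_t$. On compact sets, $(f_t-I)/t$ converges smoothly to the minimal
$n$-noid of $\xi^0$.

\emph{Step 3. The ends are graphs.} Fix $i$, rotate so that $y_i$ is a multiple
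of $(1,0)^T$, and centre $z$ at the puncture. Then $P=P_0/z+O(1)$ and $Q=O(1)$
uniformly in $t$, and $P_0$ has a nonzero limit. Introduce half-space
coordinates $(\zeta,h)$ by
\[
f=\frac1h\begin{pmatrix}h^2+|\zeta|^2&\zeta\\ \bar\zeta&1\end{pmatrix},
\qquad \zeta=tZ .
\]
The equation $df=t(Af+fA^*)$ becomes
\begin{equation}\label{half}
dZ=(P+tZQ)^2dz-h^2\bar Q^2d\bar z,\qquad
d\log h=2t\re\big(Q(P+tZQ)\,dz\big).
\end{equation}
Fix a small $\rho$. The constants $C$ below are independent of $\rho$ and $t$.
For small $t$, convergence to the minimal surface gives $|zZ+P_0^2|\le C\rho$
and $h\le2$ on $|z|=\rho$.

Follow a ray inwards as long as $|zZ|\le2|P_0|^2$. The second equation of
\eqref{half} gives $h\le2(\rho/|z|)^{Ct}$, so $|z|h\le2\rho$. The first then
gives
\[
|z^2dZ-P_0^2\,dz|\le C(\rho+t)|dz|,\qquad\text{and hence}\qquad
|zZ+P_0^2|\le C(\rho+t).
\]
So the bound $2|P_0|^2$ is never reached, and these estimates hold on
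$0<|z|\le\rho$. They show that $d(1/Z)$ is uniformly close to $-dz/P_0^2$. Thus
$1/Z$ extends to a bi-Lipschitz embedding of the disc $|z|\le\rho$, and the end
is a graph over the exterior of a Jordan curve.

\emph{Step 4. Alexandrov embeddedness.} Choose $T$ as in
Section~\ref{s.ends}, so large that the level curves of the minimal surface lie
in the discs $|z|<\rho$. Cut each end of $f_t$ along the nearby curve
$\log h=tT$ and insert the horizontal disc. After rescaling by $1/t$, the
resulting sphere is a small perturbation of the boundary of a core of the
minimal surface. So it bounds a core.

By Step 3, each disc together with its end is an entire graph in the half-space
model. Attaching the regions above these graphs shows that $f_t$ is Alexandrov
embedded. The isometry $e^{X^t}$ moves its ends to the $p_i$.

Different solutions $\xi^0$ give different spinors, and so different surfaces,
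for small $t$. Finally, $(p,w)$ corresponds diffeomorphically to the pair
consisting of the barycentre and the configuration of tangent vectors $F_i(0)$
at it. The last assertion now follows from Theorem~\ref{t.main}(iii).
\end{proof}

\appendix
\section{Basic facts about minimal surfaces}\label{facts}

We write $B_R$ and $S_R$ for a ball of radius $R$ and its boundary. Areas are
counted with multiplicity.

\paragraph{(a) Ends \cite{JM,Sch}.}
A complete annular end of finite total curvature meets large spheres $S_R$
transversally. The intersection, scaled by $1/R$, converges smoothly to a great
circle covered $d\ge1$ times. If $d=1$, the end is a graph of height
$a\log|\zeta|+a'+O(1/|\zeta|)$.

\paragraph{(b) Monotonicity \cite{CM}.}
For an $n$-noid and any choice of origin,
\[
\operatorname{Area}(M\cap B_R)\le n\pi R^2,\qquad
\int_M\frac{\langle x,N\rangle^2}{|x|^4}\le n\pi .
\]
Moreover $\int_M|\II|^2=8\pi(n-1)$.

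\paragraph{(c) Small total curvature \cite{CS,CM}.}
There are $\varepsilon_0,C>0$ such that, if a properly immersed minimal surface
has $\int_{B_R}|\II|^2=\varepsilon\le\varepsilon_0$, then
$|\II|^2\le C\varepsilon/R^2$ in $B_{R/2}$.

Let $M_m$ be a sequence of $n$-noids. Along a subsequence, the measures
$|\II|^2\,d\mathrm{Area}$ and $\langle x,N\rangle^2|x|^{-4}\,d\mathrm{Area}$
converge weakly to finite measures on $\R^3$. These have small mass on distant
shells. It follows that
\begin{equation}\label{shell}
\lim_{R\to\infty}\ \limsup_{m\to\infty}\
\sup_{M_m\cap\{R/2\le|x|\le2R\}}
\Big(R\,|\II|+\frac{|\langle x,N\rangle|}{R}\Big)=0 .
\end{equation}
For the first term this is (c). For the second, note that
$\langle x,N\rangle/R$ then has gradient $O(1/R)$, so a small integral forces a
small supremum.

\paragraph{(d) Limits of rational maps \cite[Chapter 5]{MS}.}
Let $G_m$ be rational maps of degree $d\ge1$. Along a subsequence there are
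M\"obius transformations $\sigma_m^k$, $k=1,\dots,L$, such that
$G_m\circ\sigma^k_m$ converges off a finite set to a nonconstant rational map
$G^k$, and $\sum\deg G^k=d$. For $k\ne l$, the maps
$(\sigma^k_m)^{-1}\circ\sigma^l_m$ converge to a constant off one point.

\section{The proofs of Lemmas~\ref{l.end}, \ref{l.thick} and \ref{l.limit}}
\label{proofs}

\begin{proof}[Proof of Lemma~\ref{l.end}]
Let $E$ be an end, with its limit normal pointing up. We arrange the proof so
that it can be used again for Lemma~\ref{l.limit}, and assume only that $E$ is
non-flat, with the multiplicity $d$ of fact (a). For large $R$, let $Z_R$ be the
component of $x^{-1}(S_R)\subset W$ which contains $\gamma_R=E\cap S_R$. It is a
compact surface of curvature $R^{-2}$, and
\begin{equation}\label{two}
\int_{\partial Z_R}|k_g|=o(1),\qquad \operatorname{Area}(Z_R)\ge cR^2
\end{equation}
with $c>0$ independent of $R$. The first statement follows from (a). For the
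second, properness implies that $x^{-1}(S_R)$ lies in disjoint neighbourhoods of
the punctures. So $\gamma_R$ is the whole boundary of $Z_R$, and $Z_R$ covers
almost a hemisphere.

By \eqref{two} and the Gauss--Bonnet formula, $Z_R$ has positive Euler
characteristic. So it is a disc bounded by $\gamma_R$, of area
$(2\pi+o(1))R^2$. The number of preimages under $x|_{Z_R}$ increases by $d$ as
one crosses the thin band containing $\gamma_R$ from south to north. Comparing
areas, we find that $d=1$, and that this number is $0$ below $\gamma_R$ and $1$
above it. So $Z_R$ is mapped homeomorphically onto the part of $S_R$ above
$\gamma_R$. Letting $R$ range over $[R_0,R_1]$, with $R_0$ large, we obtain a
lift to $W$ of the part $\Omega$ of the shell which lies above the graph $E$.

Let $H$ be the maximal height on $\gamma_{R_1}$. Starting at the north pole of
$Z_{R_1}$, lift the horizontal cross-sections of $B_{R_1}$ to $W$, moving
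downwards. At heights above $H$ their rims stay in the interior of $Z_{R_1}$,
and by the maximum principle their interiors do not touch $M$. Since $W$ is
complete, the whole cap of $B_{R_1}$ above the height $H$ lifts to the interior
of $W$.

Suppose a point of $E\cap B_{R_1}$ with $|\zeta|>R_0$ had height greater than
$H$. The vertical segment from it up to $S_{R_1}$ lies both in $\Omega$ and in
the cap. Its two lifts agree at the top, hence everywhere. One ends on $M$ and
the other in the interior of $W$, a contradiction. Thus
\begin{equation}\label{height}
\text{on }E\cap B_{R_1}\cap\{|\zeta|>R_0\}\text{ the height is at most its
maximum on }\gamma_{R_1}.
\end{equation}
Let $R_1\to\infty$. This excludes $a<0$. If $a=0$, the height is a harmonic
function which extends to the puncture and has a local maximum there. Then $E$
is flat, contrary to assumption. So $a>0$.

Finally, every component of $x^{-1}(\{|X|\ge R_0\})$ is noncompact, and $W$ has
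$n$ ends. So there are no components besides the $n$ which we have described.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.thick}]
On a single surface $\inf\ell/r$ is positive, because by Lemma~\ref{l.end} we
have $\ell\ge c|x|$ far out on the ends, while $r\le|x|+C$. Suppose that the
infima $\varepsilon_m$ on surfaces $M_m$ tend to zero. Choose $p_m$ with
$\ell/r\le2\varepsilon_m$, and normalize so that $x(p_m)=0$ and $r_m(0)=1$.

Along a subsequence $r_m$ converges locally uniformly to a function $r$. By (b)
and (c), the zero set $\Gamma$ of $r$ is finite. By \eqref{shell},
$r(X)\to\infty$ as $|X|\to\infty$. The pointed surfaces $(M_m,p_m)$ converge to
a connected minimal surface $\Sigma$, properly immersed in
$\R^3\setminus\Gamma$, with the area bound (b) in every ball. Logarithmic
cut-off functions at $\Gamma$ and at infinity show that $\Sigma$ is parabolic:
its positive superharmonic functions are constant. In particular its coordinate
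functions are not all bounded, so $r$ is unbounded on $\Sigma$.

We now study $\ell$ near points $q_m\to q\in\Sigma$ with $\ell(q_m)\to0$. Let
$B$ be a ball about $x(q)$ whose radius is a small multiple of $r(x(q))$. Let
$V_m\subset W_m$ be the component of $x^{-1}(B)$ containing $q_m$. Its boundary
consists of finitely many almost flat discs, each embedded in $B$ and dividing
it into two parts. Attach to $V_m$, along each disc, the part of $B$ on the
outer side. The result is a connected covering of $B$, hence a copy of $B$. So
$V_m$ is embedded, and its boundary discs are disjoint in $\R^3$.

The disc through the far end of the normal segment at $q_m$ therefore has the
same limit as the disc through $q_m$, by the maximum principle. On a
neighbourhood of fixed size it is the normal graph of a positive function over
that disc. No third disc lies between them, since it would meet the segment. So
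this function is $\ell$. As both discs are minimal, $\ell$ satisfies a linear
elliptic equation whose coefficients converge to those of the Jacobi operator.

Starting from $p_m$ and using the connectedness of $\Sigma$, we see that this
description holds on every compact subset of $\Sigma$. By Harnack's inequality,
a subsequence of $\ell/\ell(p_m)$ converges to a positive function $\psi$ with
$\Delta\psi=-|\II|^2\psi\le0$. So $\psi$ is constant. But
$\ell\ge\varepsilon_mr_m$ and $\ell(p_m)\le2\varepsilon_m$ give $\psi\ge r/2$,
which is unbounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.limit}]
Pass to a subsequence satisfying \eqref{shell}. Take $R_0$ large, $R_1>R_0$
arbitrary, and then $m$ large. For $R\in[R_0,R_1]$ the sphere $S_R$ is
transversal to $M_m$. Let $\gamma_R\subset M_m$ be the intersection curve which
approximates $E\cap S_R$, and let $Z_R\subset W_m$ be the component of
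$x^{-1}(S_R)$ containing it. We check \eqref{two}.

By \eqref{shell}, all of $M_m$ meets $S_R$ almost orthogonally, in curves whose
geodesic curvature in $S_R$ is $o(1/R)$. Their total length is $O(R)$, by (b)
and the divergence theorem applied to $\Delta|x|^2=4$. This gives the first
statement.

By \eqref{shell} again, $r_m\ge R/4$ near $S_R$. By Lemma~\ref{l.thick}, the
normal segments of length $c_nR/4$ which start near $\gamma_R$ lie in $W_m$.
They fill an almost flat half-ball about a point of $\gamma_R$, with radius a
fixed multiple of $R$. This gives the second statement.

From \eqref{two}, the proof of Lemma~\ref{l.end} shows that $d=1$ and that
\eqref{height} holds for the domain in $M_m$ which approximates $E$. Letting
$m\to\infty$ gives \eqref{height} for $E$, for every $R_1$. As before, $a>0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BPS} A.\,I. Bobenko, T.\,V. Pavlyukevich, B.\,A. Springborn, Hyperbolic
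constant mean curvature one surfaces: spinor representation and trinoids in
hypergeometric functions, Math. Z. 245 (2003); arXiv:math/0206021.
\bibitem{Br} R. Bryant, Surfaces of mean curvature one in hyperbolic space,
Ast\'erisque 154--155 (1987).
\bibitem{CS} H.\,I. Choi, R. Schoen, The space of minimal embeddings of a surface
into a three-dimensional manifold of positive Ricci curvature, Invent. Math. 81
(1985).
\bibitem{CM} T.\,H. Colding, W.\,P. Minicozzi II, \emph{A Course in Minimal
Surfaces}, AMS, 2011.
\bibitem{CR} C. Cos\'{\i}n, A. Ros, A Plateau problem at infinity for properly
immersed minimal surfaces with finite total curvature, Indiana Univ. Math. J. 50
(2001).
\bibitem{DE} A. Douady, C.\,J. Earle, Conformally natural extension of
homeomorphisms of the circle, Acta Math. 157 (1986).
\bibitem{GT} Q. Gendron, G. Tahar, Isoresidual fibration and resonance
arrangements, Lett. Math. Phys. 112 (2022).
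\bibitem{JM} L.\,P. Jorge, W.\,H. Meeks III, The topology of complete minimal
surfaces of finite total Gaussian curvature, Topology 22 (1983).
\bibitem{KUY1} S. Kato, M. Umehara, K. Yamada, An inverse problem of the flux for
minimal surfaces, Indiana Univ. Math. J. 46 (1997); arXiv:dg-ga/9709006.
\bibitem{KUY2} S. Kato, M. Umehara, K. Yamada, General existence of minimal
surfaces of genus zero with catenoidal ends and prescribed flux, Comm. Anal.
Geom. 8 (2000); arXiv:dg-ga/9709007.
\bibitem{Ma} L. Mazet, The Plateau problem at infinity for horizontal ends and
genus 1, arXiv:math/0312080.
\bibitem{MS} D. McDuff, D. Salamon, \emph{$J$-holomorphic Curves and Symplectic
Topology}, AMS, 2004.
\bibitem{MPR} W.\,H. Meeks III, J. P\'erez, A. Ros, Uniqueness of the Riemann
minimal examples, Invent. Math. 133 (1998).
\bibitem{PP} F. Pacard, F.\,A.\,A. Pimentel, Attaching handles to Bryant
surfaces, arXiv:math/0112224.
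\bibitem{Ros} A. Ros, Compactness of spaces of properly embedded minimal surfaces
with finite total curvature, Indiana Univ. Math. J. 44 (1995).
\bibitem{RT} H. Rosenberg, E. Toubiana, Complete minimal surfaces and minimal
herissons, J. Differential Geom. 28 (1988).
\bibitem{RUY} W. Rossman, M. Umehara, K. Yamada, Irreducible constant mean
curvature 1 surfaces in hyperbolic space with positive genus, T\^ohoku Math. J.
49 (1997).
\bibitem{Sch} R. Schoen, Uniqueness, symmetry, and embeddedness of minimal
surfaces, J. Differential Geom. 18 (1983).
\bibitem{UY} M. Umehara, K. Yamada, Metrics of constant curvature 1 with three
conical singularities on the 2-sphere, Illinois J. Math. 44 (2000).
\end{thebibliography}

\end{document}
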